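\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{constr}[subsubsection]{Construction}
\newtheorem{rem}[subsubsection]{Remark}

\newcommand{\nc}{\newcommand}
\nc{\cA}{\mathcal A}\nc{\cB}{\mathcal B}\nc{\cC}{\mathcal C}\nc{\cE}{\mathcal E}
\nc{\cH}{\mathcal H}\nc{\cI}{\mathcal I}\nc{\cL}{\mathcal L}\nc{\cN}{\mathcal N}
\nc{\cO}{\mathcal O}\nc{\cW}{\mathcal W}\nc{\cX}{\mathcal X}\nc{\cY}{\mathcal Y}
\nc{\cZ}{\mathcal Z}\nc{\fa}{\mathfrak a}\nc{\BB}{\mathbb B}\nc{\one}{\mathbf 1}
\nc{\gch}{\check{\mathfrak g}}\nc{\mch}{\check{\mathfrak m}}
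\nc{\la}{\langle}\nc{\ra}{\rangle}
\nc{\temp}{\mathrm{temp}}\nc{\atemp}{\mathrm{atemp}}
\nc{\gen}{\text{-gen}}\nc{\op}{\mathrm{op}}
\DeclareMathOperator{\Shv}{Shv}\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Sph}{Sph}\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Eis}{Eis}\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Av}{Av}\DeclareMathOperator{\HL}{HL}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\Par}{Par}\DeclareMathOperator{\Hecke}{Hecke}
\DeclareMathOperator*{\colim}{colim}
\renewcommand{\subset}{\subseteq}\renewcommand{\supset}{\supseteq}

\begin{document}

\title{Automorphic gluing with arbitrary ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the category of automorphic sheaves of any level is glued from the tempered categories of $G$ and of its Levi subgroups. This holds for D-modules in characteristic zero and for $\ell$-adic sheaves in every characteristic. It extends the theorem of Beraldo and Chen, which concerns unramified D-modules. We deduce it from a finer statement in which no Hecke operator appears: a sheaf supported outside a sufficiently large Harder--Narasimhan truncation is the same thing as a compatible system of truncated constant terms.
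\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper strengthens the automorphic gluing theorem of Beraldo and Chen \cite{BC} in three ways:
\begin{itemize}
\item the level is an arbitrary compact open subgroup;
\item the ground field may have any characteristic, if one uses $\ell$-adic sheaves;
\item the gluing of anti-tempered objects, which is the core of their theorem, is shown to hold already for all sheaves supported far enough towards infinity.
\end{itemize}

\subsection{Rough statement of the main result}

Let $k$ be an algebraically closed field, $X$ a smooth projective connected curve of genus $g$, and $G$ a connected reductive group over $k$. The symbol $\Shv$ denotes either D-modules (if $\operatorname{char}k=0$) or ind-constructible $\overline{\mathbb Q}_\ell$-sheaves (with $\ell\ne\operatorname{char}k$).

Fix a finite set $\Sigma\subset X$ and a point $x\notin\Sigma$. Let $\mathbf O\subset\mathbf F$ be the products of the complete local rings and of the local fields at $\Sigma$. For an effective divisor $D$ with support $\Sigma$, let $K_D\subset G(\mathbf O)$ be the principal congruence subgroup. A group subscheme $K\subset G(\mathbf F)$ is \emph{compact open} if it contains some $K_D$ and $K/K_D$ is a smooth separated scheme of finite type. Let $\Bun_K$ be the stack of $G$-bundles of level $K$.

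The spherical category $\Sph_G$ acts on $\Shv(\Bun_K)$ at $x$, and this defines tempered and anti-tempered objects. We prove that $\Shv(\Bun_K)$ can be recovered from its tempered part and the tempered parts of the analogous categories for the Levi subgroups.

\subsection{Construction of the glued category}

Let $\Par$ be the poset of standard parabolics. For $Q\in\Par$, the parabolic category $\cI(Q)$ consists of the sheaves on the prestack of bundles of level $K$ with a generic $Q$-reduction that are, stratum by stratum, pulled back from the Levi quotient. In particular $\cI(G)=\Shv(\Bun_K)$. For $Q'\subset Q$ there is an adjunction
\[\Eis:\cI(Q')\rightleftarrows\cI(Q):\CT.\]

If $P\supset Q$ has Levi quotient $M$, restriction to strata takes $\cI(Q)$ to a parabolic category for $M$. The building block $\cW(P\supset Q)\subset\cI(Q)$ consists of the objects whose restriction is $M$-tempered. Its inclusion has a right adjoint $\temp_P$. (If $K\not\subset G(\mathbf O)$, these conditions are imposed after pullback to level $K_D$.) The blocks form a diagram indexed by the twisted arrows of $\Par$.

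\begin{mainthm}\label{A}
For every compact open $K$, the functors $\temp_P\circ\CT$ define a $\Sph_G$-linear equivalence
\[\gamma:\Shv(\Bun_K)\xrightarrow{\ \simeq\ }\lim_{[P\supset Q]\in\Tw(\Par)^\op}\cW(P\supset Q).\]
\end{mainthm}

For D-modules and $\Sigma=\emptyset$, these are the categories and functors of \cite{BC}, and Theorem \ref{A} is their main theorem.

\subsection{Gluing near infinity}

Suppose $K_D\subset K\subset G(\mathbf O)$. A bundle with a generic $P$-reduction has a Harder--Narasimhan type $\mu_P$, that of the associated Levi bundle. We regard it as a rational coweight of the adjoint group of $G$. For such a coweight $\theta$, let $\partial\cI(P)\subset\cI(P)$ consist of the objects supported on the closed locus $\{\mu_P\not\le\theta\}$. For $P=G$, the complement of this locus is quasi-compact in each connected component.

\begin{mainthm}\label{B}
There is a constant $c=c(G,X,\deg D)\ge0$ such that, if $\la\alpha_i,\theta\ra\ge c$ for all simple roots $\alpha_i$, the truncated constant terms define an equivalence
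\[\partial\cI(G)\xrightarrow{\ \simeq\ }\lim_{P\ne G}\partial\cI(P).\]
In characteristic zero one can take $c=\max(0,\,2g-2+\deg D)$.
\end{mainthm}

Theorem \ref{B} appears to be new even for unramified D-modules. The value of $c$ cannot be lowered in general (Remark \ref{sharp}).

\subsection{Proving that $\gamma$ is an equivalence}

As in \cite{BC}, induction on the parabolic reduces Theorem \ref{A} to a gluing theorem for anti-tempered objects. At that point Beraldo and Chen use Deligne--Lusztig duality \cite{Ch}, miraculous duality and second adjointness. We do not have these tools at arbitrary level, and we use none of them. Instead we show that the anti-tempered diagram is a \emph{retract} of the diagram in Theorem \ref{B}.

To prove Theorem \ref{B}, we cut the boundary into strata on each of which one simple root is large. On such a stratum the parabolics cancel in pairs. A bound on the norm of Harder--Narasimhan types then gives essential surjectivity.

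\subsection{Earlier work}

Tempered objects were defined in \cite{AG1}. Spectral gluing is due to Arinkin--Gaitsgory \cite{AG2} and Beraldo \cite{Be1}. Automorphic gluing was proved for $SL_2$ in \cite{Be2} and for all $G$ in \cite{BC}. Since then the geometric Langlands conjecture has been proved in characteristic zero (see \cite{GR1}) and transferred in part to characteristic $p$ \cite{GR2}. These results are unramified, and in characteristic $p$ they concern sheaves with nilpotent singular support. We know of no earlier form of Theorem \ref{A} with level structure, or for all $\ell$-adic sheaves in characteristic $p$.

Several ideas below are borrowed. The cancellation in pairs is the one behind Arthur's truncation operator \cite{Ar}, and the boundary strata are of the kind used by Drinfeld and Gaitsgory \cite{DG}. Testing unipotent equivariance by modifications at an auxiliary point goes back to \cite{Ga1}. Proposition \ref{ram} extends Beraldo's geometric Ramanujan theorem, and its proof uses his t-structure description of anti-tempered objects \cite{Be2}. For unramified D-modules, the properties of the building blocks in Section \ref{s:temp} are essentially contained in \cite{BC}.

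\begin{rem}
Theorem \ref{A} holds for each $x\notin\Sigma$, but we do not prove that the blocks are independent of $x$. For unramified D-modules, independence of the tempered subcategory is the theorem of \cite{FR}. We also do not treat outer forms of $G$.
\end{rem}

\subsection{Structure of the paper}

Section \ref{s:prel} sets up the parabolic categories with level structure. Section \ref{s:temp} studies their tempered objects and constructs the building blocks. Section \ref{s:main} reduces Theorem \ref{A} to its anti-tempered version. Section \ref{s:proof} proves that version, together with Theorem \ref{B}.

\section{Preliminaries}\label{s:prel}

After fixing conventions in \S\ref{ss:shv}, we describe the moduli spaces in \S\ref{ss:level} and their reduction theory in \S\ref{ss:HN}. The parabolic categories are defined in \S\ref{ss:I}, and temperedness is recalled in \S\ref{ss:sat}.

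\subsection{Sheaves}\label{ss:shv}

Prestacks are locally of finite type, and a \emph{test scheme} is an affine scheme of finite type mapping to one. The category $\Shv$ of a prestack is the limit over its test schemes along $!$-pullbacks. Restriction $F|_Z$ always means $!$-pullback.

A locally closed subset $Z$ is identified with the sub-prestack of points landing in it set-theoretically. We write $F_Z$ for the $*$-extension of $F|_Z$. Its restriction to any subset disjoint from $Z$ is zero. A partition into locally closed strata that is finite on each test scheme detects the vanishing of objects.

If $p$ is pseudo-proper, $p^!$ has a left adjoint $p_!$ that commutes with $!$-base change \cite[\S1.5]{Ga2}. Call a map $q$ \emph{unipotent} if it is a composite of affine space fibrations and torsors under vector bundle stacks $V^1/V^0$. Then $q^!$ is fully faithful. It has a continuous right adjoint $q_\flat$, a shift of $q_*$, that commutes with $!$-base change. So membership in the image of $q^!$ can be tested over strata of the target. If only stacks with $V^0\to V^1$ surjective occur, $q^!$ is an equivalence.

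A \emph{decomposition} of a category is a pair $(\cB,\cB')$ of cocomplete stable subcategories with $\Hom(\cB,\cB')=0$, such that every object lies in a triangle $F_1\to F\to F_2$ with $F_1\in\cB$ and $F_2\in\cB'$. We freely identify a colimit of cocomplete categories with the limit along the right adjoints.

\subsection{Level data and generic reductions}\label{ss:level}

For a group $H$, let $H_D$ be the Weil restriction of $H\times D$ to $k$. To pass to Levi subgroups we need a flexible notion of level.

\begin{defn}
A \emph{level datum} is an algebraic stack $\cZ$ of finite type with affine diagonal, together with a map $\cZ\to\BB G_D$. We put
\[\cX=\Bun_G\times_{\BB G_D}\cZ.\]
\end{defn}

For $K_D\subset K\subset G(\mathbf O)$, the datum $\cZ=\BB(K/K_D)$ gives $\cX=\Bun_K$. We work with a fixed level datum everywhere except in \S\ref{ss:K}.

Let $P\in\Par$ have Levi quotient $M=M_P$ and unipotent radical $U_P$. Then $\cZ_P=\cZ\times_{\BB G_D}\BB P_D\to\BB M_D$ is a level datum for $M$. A superscript $M$ marks objects attached to $(M,\cZ_P)$, and a parabolic $Q\subset P$ also denotes its image in $M$. With $\Bun_G^{Q\gen}$ as in \cite{Bar}, put
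\[\cX_Q=\cX\times_{\Bun_G}\Bun_G^{Q\gen},\qquad \cY_P=\cX\times_{\Bun_G}\Bun_P,\qquad \cY_{P,Q}=\cX_Q\times_{\cX_P}\cY_P .\]
Write $p:\cX_Q\to\cX_P$ for the natural map. Since $P/Q$ is a flag variety of $M$, we have $\cY_{P,Q}=\cY_P\times_{\cX^M}\cX^M_Q$. This gives a diagram
\[\cX^M_Q\xleftarrow{\ q\ }\cY_{P,Q}\xrightarrow{\ \iota\ }\cX_Q .\]

The map $q$ is unipotent. Indeed, it is a base change of $\Bun_P\to\Bun_M\times_{\BB M_D}\BB P_D$. Filter $U_P$ so that the graded pieces $\mathfrak u_a$ are representations of $M$. Then this map is a composite of torsors under the stacks $R\Gamma(X,(\mathfrak u_a)_\cE(-D))[1]$, where $\cE$ is the universal $M$-bundle.

At a geometric point of $\cX_P$ the generic reduction extends to all of $X$. Let $d_P$ be the degree of the line bundle attached to the sum $\chi_P$ of the roots of $U_P$.

\begin{lem}\label{geom}
\begin{enumerate}
\item The function $d_P$ is upper semicontinuous. Up to nilpotents, $\iota$ identifies the open and closed subset $\{d_P=a\}$ of $\cY_{P,Q}$ with the subset $\{d_P=a\}$ of $\cX_Q$.
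\item The map $p:\cX_Q\to\cX_P$ is pseudo-proper and has closed diagonal.
\end{enumerate}
\end{lem}

\begin{proof}
This is the argument of \cite{Bar}. Embed $G/P$ in $\mathbb P(V)$ as the orbit of a line on which $P$ acts by $\chi_P$. Zariski locally on a test scheme $S$, a generic reduction of a bundle $\cE$ is given by a quasi-map. That is a map $\cL\to V_\cE$ from a line bundle, nonzero on each fiber, with values in the cone over $G/P$.

Its zero scheme is finite over $S$. After a base change, the reduction is defined everywhere exactly when the zero scheme is flat. So $\cY_P\times_{\cX_P}S$ is the flattening stratification, and $d_P$ is $\deg\cL$ plus the length of the zero scheme. This proves (1).

Quasi-maps of fixed degree form a projective $S$-scheme, and generic agreement of two quasi-maps is a closed condition. Hence $\cX_P\to\cX$ has closed diagonal and, up to Zariski sheafification, its fibers are colimits of proper schemes. The same holds for $Q$. The fibers of $p$ are closed in those of $\cX_Q\to\cX$, which gives (2).
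\end{proof}

\subsection{Harder--Narasimhan types}\label{ss:HN}

Let $I$ index the simple roots, and let $I_P\subset I$ index those of $M_P$. Let $\fa$ be the space of rational coweights of $G/Z_G$. We give it the dominance order and a rational Weyl-invariant inner product. The degrees of the characters of a parabolic bundle define its \emph{slope} in $\fa$. All slopes lie in one lattice $\Lambda\subset\fa$.

We use the following facts, valid in any characteristic (\cite{Beh}, \cite{Sch}, \cite[\S7]{DG}). An $M$-bundle over an algebraically closed field has a unique \emph{canonical} reduction to a standard parabolic: its Levi bundle is semistable, and its slope is positive on the remaining simple roots of $M$. This slope is the \emph{type} of the bundle. It is $\ge$ the slope of every parabolic reduction. The type is constructible on $\Bun_M$, and in a connected component the bundles of a given type form a quasi-compact locus.

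For a geometric point $z$ of $\cX_P$, let $\mu_P(z)$ be the type of its $M$-bundle. Let $\cX_P(\mu)$ be the locus where $\mu_P=\mu$.

\begin{lem}\label{HN}
Let $Q\subset P$, with $M=M_P$.
\begin{enumerate}
\item For $z\in\cX_Q$ we have $\mu_Q(z)\le\mu_P(pz)$ and $\|\mu_P(pz)\|\le\|\mu_Q(z)\|$.
\item The function $\mu_P$ takes finitely many values on each test scheme. The preimage of an upward closed subset of $\Lambda$ is closed.
\item If $\la\alpha_i,\mu\ra>0$ for all $i\in I_P\setminus I_Q$, then $p$ restricts to a map $\cX_Q(\mu)\to\cX_P(\mu)$ that is bijective on geometric points.
\item There is a constant $c$ as in Theorem \ref{B} with the following property. If $\la\alpha_i,\mu\ra>c$ for all $i\in I_P\setminus I_Q$, then pullback along $\cY^M_Q\to\cX^{M_Q}$ is an equivalence over the locus of type $\mu$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Shrinking $Q$, we may assume that the $M_Q$-bundle is semistable, of slope $\mu$. Let $\cE$ be the $M$-bundle, with canonical reduction to $R\subset M$ of slope $\nu$. We know that $\mu\le\nu$.

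A positive multiple of $\nu$ corresponds to an $M$-dominant character $\chi$ of $R$. If $V$ is its Weyl module, we get a line subbundle $\cL\subset V_\cE$ of degree $\la\chi,\nu\ra$. Let $w$ be the generic relative position of the two reductions, chosen minimal in its coset so that $w\chi$ is $M_Q$-dominant. The projection $QwR/R\to M_Q/(M_Q\cap wRw^{-1})$ gives a parabolic reduction of the $M_Q$-bundle. Let $\cL'$ be its line bundle attached to $w\chi$.

Filter $V$ by the weights of a central cocharacter of $M_Q$ that contracts $U_Q$. Then $\cL'$ is a subbundle of a graded piece of $V_\cE$, and $\cL$ maps nontrivially to $\cL'$. By semistability,
\[\la\chi,\nu\ra\le\deg\cL'\le\la w\chi,\mu\ra.\]
So $(\nu,\nu)\le(w\nu,\mu)$, and $\|\nu\|\le\|\mu\|$.

(2) By Lemma \ref{geom}, $\mu_P$ is constructible. Let $S$ be an irreducible test scheme with generic type $\mu$, whose generic canonical reduction is to $Q$. Taking the closure of that reduction among quasi-maps gives an irreducible $S'$, proper and surjective over $S$, with a lift $S'\to\cX_Q$.

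Let $\nu$ be the slope at a point of $S'$. Lemma \ref{geom}(1) for the maximal parabolics gives $\la\varpi_i,\nu-\mu\ra\ge0$ for the fundamental weights $\varpi_i$ with $i\notin I_Q$. As $\nu-\mu$ is central in $M_Q$, it follows that $\nu\ge\mu$. Hence $\mu_P\ge\mu$ on all of $S$.

(3) Under the hypothesis, a reduction of type $\mu$ that is canonical for the $M_Q$-bundle is canonical for the $M$-bundle. Conversely, the canonical parabolic of an $M$-bundle of type $\mu$ lies in $Q$. Now use uniqueness of the canonical reduction.

(4) We need $H^1(X,(\mathfrak u_a)_\cE(-D))=0$ for the graded pieces $\mathfrak u_a$ of $U_Q/U_P$ and for $\cE$ of type $\mu$. We may assume that $\mu$ is $M_Q$-dominant. Then $\la\alpha,\mu\ra>c$ for every root $\alpha$ of $U_Q/U_P$.

In characteristic zero, $(\mathfrak u_a)_\cE$ is filtered by semistable bundles of slopes $\la\alpha,\mu\ra$ by \cite{RR}. So $c=\max(0,2g-2+\deg D)$ works.

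In general, the semistable bundles for the adjoint group of a Levi form a quasi-compact stack. Hence every bundle of type $\mu$ has a Borel reduction whose slope is at uniformly bounded distance from $\mu$. Then $(\mathfrak u_a)_\cE$ is filtered by line bundles of degrees $\la\alpha,\mu\ra+O(1)$, and a large $c$ works.
\end{proof}

\subsection{The parabolic category}\label{ss:I}

For $Q\subset P$, put
\[r_P=q_\flat\,\iota^!:\Shv(\cX_Q)\longrightarrow\Shv(\cX^M_Q).\]
By base change, $r_P$ commutes with the pullbacks $p^!$ between parabolics contained in $P$. Also $r_P=r^{M_R}_P\circ r_R$ for $P\subset R$.

\begin{defn}
Let $\cI(Q)\subset\Shv(\cX_Q)$ consist of the objects whose restriction to $\cY_Q$ is pulled back from $\cX^{M_Q}$. Let $\cN(Q)=\ker r_Q$.
\end{defn}

We have $\cY_Q=\cY_{P,Q}\times_{\cX^M_Q}\cY^M_Q$, and $\cY^M_Q$ stratifies $\cX^M_Q$. Testing over these strata gives
\begin{equation}\label{e:I}
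F\in\cI(Q)\iff\iota^!F\simeq q^!E\ \text{ for some }E\in\cI^M(Q).
\end{equation}
In that case $E=r_PF$. Thus $r_P:\cI(Q)\to\cI^M(Q)$ is conservative.

Let $Q'\subset Q\subset P$ and $F\in\cI(Q')$. Base change gives $\iota^!p_!F\simeq q^!p_!r_PF$. Taking $P=Q$ shows that $p_!$ restricts to a functor $\Eis:\cI(Q')\to\cI(Q)$. For general $P$, the formula says that $\Eis$ commutes with $r_P$.

The next lemma will be used twice.

\begin{lem}\label{formal}
Let $\cB,\cB'\subset\Shv(\cY_{P,Q})$ be cocomplete stable subcategories, closed under projection to the level sets of $d_P$. Let $\widetilde\cB,\widetilde\cB'$ be their preimages under $\iota^!$, and assume $\Hom(\widetilde\cB,\widetilde\cB')=0$. If $\iota^!F$ lies in a triangle with first term in $\cB$ and third term in $\cB'$, then $F$ lies in a triangle $F_1\to F\to F_2$ with $F_1\in\widetilde\cB$ and $F_2\in\widetilde\cB'$.
\end{lem}

\begin{proof}
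By orthogonality, the objects that have such a triangle form a stable subcategory, on which the triangle is functorial. It contains each $F_{\{d_P=a\}}$, by $*$-extension from $\cY_{P,Q}$. Hence it contains each $F_{\{a\le d_P\le b\}}$. Now
\[F=\lim_{b\to\infty}\ \colim_{a\to-\infty}F_{\{a\le d_P\le b\}}.\]
On a fixed test scheme these systems are eventually constant. So are the systems of first and third terms, because both parts of $F_{\{d_P=a\}}$ restrict to zero off $\{d_P=a\}$. Their limits and colimits therefore commute with $\iota^!$, and give the triangle for $F$.
\end{proof}

\begin{constr}\label{tau}
For a point $y\notin\Sigma$, let $\cX_Q[y]\subset\cX_Q$ be the subfunctor where the reduction is defined at $y$. Every test scheme of $\cX_Q$ factors Zariski locally through some $\cX_Q[y]$.

Choose a central cocharacter $\lambda$ of $M_Q$ with $\la\alpha_i,\lambda\ra>0$ for $i\notin I_Q$, and a coordinate $t$ at $y$. Conjugation by $\lambda(t)$ maps $Q(\cO_y)$ into itself. So modifying the $Q$-bundle at $y$ by $\lambda(t)^{-1}$ defines a map
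\[\tau:\cX_Q[y]\to\cX_Q[y].\]
It is a fibration whose fiber is the affine space $Q(\cO_y)/\lambda(t)Q(\cO_y)\lambda(t)^{-1}$. It satisfies $\tau^{-1}(\cY_Q)=\cY_Q$, and likewise for the subfunctors $\cX_Q[y]\cap\cX_Q[y']$. On $\cY_Q$ it covers an automorphism of $\cX^{M_Q}$, namely a central twist, and it adds $\lambda$ to the type.
\end{constr}

\begin{prop}\label{av}
\begin{enumerate}
\item An object $F$ lies in $\cI(Q)$ if and only if, for all $y$ and $m$, its restriction to $\cX_Q[y]$ is in the image of $(\tau^m)^!$.
\item The pair $(\cI(Q),\cN(Q))$ is a decomposition of $\Shv(\cX_Q)$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a type $\mu$. By Lemma \ref{HN}(4), for $m\gg0$ the pullback along $\cY_Q\to\cX^{M_Q}$ is an equivalence over the locus of type $\mu+m\lambda$. So over the locus of type $\mu$ in $\cY_Q$, the functors $(\tau^m)^!$ and $q^!$ have the same image for $m\gg0$, and $(\tau^m)_\flat$ and $q_\flat$ have the same kernel. For every $m$, the image of $q^!$ lies in that of $(\tau^m)^!$. Testing on strata gives (1).

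For (2), Lemma \ref{formal} reduces us to showing $\Hom(F,F')=0$ for $F\in\cI(Q)$ and $F'\in\cN(Q)$. The prestack $\cX_Q$ is the filtered union of the subsets $\{\mu_Q\in\Omega\}$, where $\Omega\subset\Lambda$ is finite and order-convex. By Zariski descent, $\Hom(F,F')$ is thus a limit of the Hom complexes over the prestacks
\[\cX_Q[y_0]\cap\dots\cap\cX_Q[y_n]\cap\{\mu_Q\in\Omega\}.\]
Use $\tau$ at $y_0$, and take $m$ large for all $\mu\in\Omega$. On this prestack $F$ is in the image of $(\tau^m)^!$, while $(\tau^m)_\flat F'=0$. So the Hom complex vanishes.
\end{proof}

Let $\Av:\Shv(\cX_Q)\to\cI(Q)$ be the resulting continuous projector. The right adjoint of $\Eis$ is $\CT=\Av\circ p^!$. We record two compatibilities.
\begin{itemize}
\item The functor $r_P$ sends $\cI(Q)$ to $\cI^M(Q)$ and $\cN(Q)$ to $\cN^M(Q)$. So it commutes with $\Av$ and $\CT$, compatibly with the adjunction $(\Eis,\CT)$.
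\item If $Z\subset\cX_Q$ is a locally closed union of loci $\cX_Q(\mu)$, then $F\mapsto F_Z$ preserves $\cI(Q)$ and $\cN(Q)$. So it commutes with $\Av$.
\end{itemize}

\subsection{Temperedness}\label{ss:sat}

Call an object of $\Sph_G$ \emph{bounded} if its underlying sheaf on $\Gr_G$ is compact. Bounded objects generate $\Sph_G$ under colimits. Put $A=\Sym(\gch[-2])$. The derived Satake equivalence \cite[Theorem 5]{BF} identifies bounded objects, monoidally, with perfect $\check G$-equivariant $A$-modules, and $\IC_V$ with $V\otimes A$. As is standard, we use it for reductive $G$ and in both sheaf theories. Only the equivalence of triangulated categories is needed.

Call a bounded object \emph{punctual} if its module has finite-dimensional total cohomology. Punctual objects are compact, since a power of $H^{>0}(\BB G)$ kills them. They generate the subcategory of \emph{tempered} objects, whose right orthogonal consists of the \emph{anti-tempered} objects. Call an object \emph{infinitely connective} if it is a sequential colimit of bounded objects whose top perverse degrees tend to $-\infty$.

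We use the following consequences of derived Satake (\cite[\S12]{AG1}, \cite[\S2]{Be2}).
\begin{itemize}
\item[(S1)] Bounded objects are dualizable. So continuous adjoints of $\Sph_G$-linear functors are linear. If $\Sph_G$ preserves a subcategory whose right orthogonal is cocomplete, it preserves that orthogonal.
\item[(S2)] Infinitely connective objects are anti-tempered. There is a triangle $\one^\temp\to\one\to\one^\atemp$, supported on the neutral component of $\Gr_G$, with $\one^\temp$ tempered and $\one^\atemp$ infinitely connective.
\item[(S3)] Convolution with this triangle gives a decomposition of any $\Sph_G$-module into tempered and anti-tempered objects. Both parts are preserved by the action and by linear functors. Tempered objects of $\Sph_G$ kill the anti-tempered part, and anti-tempered ones kill the tempered part.
\end{itemize}
For (S2), note that a punctual object has no maps to $\IC_V[n]$ for $n\gg0$, uniformly in $V$. The triangle is the colimit of the triangles $(A/A_+^n)^\vee\to A\to(A_+^n)^\vee$, where $A_+$ is the augmentation ideal. The third term has perverse degrees $\le-2n$, because $A_+^n$ has a linear resolution.

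Hecke modifications at $x$ affect neither level data nor generic reductions. So $\Sph_G$ acts on each $\Shv(\cX_Q)$, and $p^!$ and $p_!$ are linear.

\section{Tempered objects in the parabolic category}\label{s:temp}

In \S\ref{ss:HL} we prove a local statement on hyperbolic localization. In \S\ref{ss:W} we use it to construct the building blocks. In \S\ref{ss:ram} we show that objects vanishing near infinity are tempered. Throughout, $M$ is the Levi quotient of $P$.

\subsection{Hyperbolic localization}\label{ss:HL}

Let $\HL:\Sph_G\to\Sph_M$ be $!$-restriction to $\Gr_P$ followed by $*$-direct image to $\Gr_M$. Write $\HL=\bigoplus_\nu\HL^\nu$, with $\nu\in\pi_0(\Gr_M)$.

We use two standard properties on bounded objects. First, $\HL$ preserves boundedness, and $\HL^\nu$ is t-exact up to a shift that depends only on $\nu$ and vanishes for $\nu=0$ \cite[\S15]{BR}. Second, there are functorial isomorphisms
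\begin{equation}\label{e:mon}
\HL(\cH\star\cH')\simeq\HL(\cH)\star\HL(\cH').
\end{equation}
Indeed, on the Beilinson--Drinfeld Grassmannian with legs at $0$ and $t\in\mathbb A^1$, convolution is the nearby cycles functor applied to the external product. Hyperbolic localization commutes with external products, and with nearby cycles by \cite[Theorem 3.3]{Ri}.

\begin{prop}\label{HL}
The functor $\HL$ preserves punctual objects, and $\HL(\one^\atemp)$ is anti-tempered.
\end{prop}

\begin{proof}
Each $\HL^\nu(\one^\atemp)$ is infinitely connective, which proves the second claim.

Let $\xi_G:\IC_{\gch}[-2]\to\one$ correspond to the multiplication map $\gch[-2]\otimes A\to A$. A bounded object $\cH$ is punctual if and only if the morphism $\xi_G^{\star n}\star\cH$ is zero for some $n$. Indeed, this says that $A_+^n$ maps to zero in the Ext algebra of the corresponding perfect module. By \eqref{e:mon}, it suffices to show that $\xi_M$ factors through $\HL(\xi_G)$.

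The map $\HL(\xi_G)$ vanishes off the neutral component. Write $\HL^0(\IC_{\gch})=\IC_W$. On the neutral component, $\HL(\xi_G)$ equals $\xi_M\circ\phi$ for an $\check M$-linear map $\phi:W\to\mch$. We claim that $\phi$ is surjective, so that it has a section.

A class $z\in H^{2n}(\BB G)=\Hom(\one[-2n],\one)$ factors through $\xi_G^{\star n}$. By \eqref{e:mon}, for $n>0$ its restriction to $H^{2n}(\BB M)=(\Sym^n\mch)^{\check M}$ lies in the ideal generated by $\phi(W)$. So all such restrictions vanish on the annihilator of $\phi(W)$ in $\mch^*$. Since $H^*(\BB M)$ is finite over $H^*(\BB G)$, this annihilator lies in the nilpotent cone. It is an $\check M$-stable linear subspace, hence zero.
\end{proof}

\subsection{The building blocks}\label{ss:W}

\begin{lem}\label{hecke}
Let $Q\subset P$, $F\in\cI(Q)$, $E=r_PF$ and $\cH\in\Sph_G$.
\begin{enumerate}
\item If $\cH$ is bounded, $\iota^!(\cH\star F)$ is a finite extension of the objects $q^!(\HL^\nu(\cH)\star E)$.
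\item If $E$ is supported on one level set of $d_P$, then $\iota^!(\cH\star F)\simeq q^!(\HL(\cH)\star E)$.
\end{enumerate}
\end{lem}

\begin{proof}
By base change, $\iota^!(\cH\star F)$ is a direct image along the twisted product $\cY_{P,Q}\widetilde\times\Gr_G\to\cY_{P,Q}$. Stratify the source by the change in $d_P$ under the modification. The disjoint union of the strata is $\cY_{P,Q}\widetilde\times\Gr_P$.

There the sheaf being pushed forward is the $!$-tensor product of $\cH|_{\Gr_P}$ with a pullback of $E$. This pullback factors through $\cY_{P,Q}\widetilde\times\Gr_M$, which is the base change along $q$ of the Hecke stack of $\cX^M_Q$. By the projection formula, the component $\nu$ of $\Gr_P$ contributes $q^!(\HL^\nu(\cH)\star E)$.

In case (1), finitely many strata contribute. In case (2), only one stratum contributes over each level set of $d_P$ in the base.
\end{proof}

Taking $P=Q$, we see that $\Sph_G$ preserves $\cI(Q)$. By (S1) it preserves $\cN(Q)$, and $\Eis$ and $\CT$ are $\Sph_G$-linear. In the same way $\Sph_M$ acts on $\cI^M(Q)$.

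\begin{defn}
For $Q\subset P$, an object $F\in\cI(Q)$ is \emph{$P$-tempered} (resp.\ \emph{$P$-anti-tempered}) if $r_PF$ is tempered (resp.\ anti-tempered) for $\Sph_M$. These objects form subcategories $\cW(P\supset Q)$ and $\cA(P\supset Q)$.
\end{defn}

For $P=G$ these are the usual notions. By (S2), both conditions can be checked on each level set of $d_P$.

\begin{thm}\label{blocks}
Let $Q\subset P$.
\begin{enumerate}
\item A $P$-anti-tempered object is $G$-anti-tempered. A $P$-tempered object that restricts to zero on some $\{d_P>b\}$ is $G$-tempered.
\item The pair $(\cW(P\supset Q),\cA(P\supset Q))$ is a decomposition of $\cI(Q)$ into $\Sph_G$-submodules.
\item The functors $\Eis$ and $\CT$ between parabolics contained in $P$ preserve $P$-tempered and $P$-anti-tempered objects.
\item If $P\subset R$, then $\cW(R\supset Q)\subset\cW(P\supset Q)$.
\end{enumerate}
\end{thm}

\begin{proof}
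(1) Let $F$ be $P$-anti-tempered and $\cH$ punctual. By Proposition \ref{HL} and (S3), all the terms in Lemma \ref{hecke}(1) vanish. So $\cH\star F=0$, and hence $\one^\temp\star F=0$.

Now let $F$ be $P$-tempered and zero on $\{d_P>b\}$. Then $F=\colim_aF_{\{a\le d_P\le b\}}$, so we may assume that $r_PF$ is supported on one level set. Lemma \ref{hecke}(2) and Proposition \ref{HL} give $\one^\atemp\star F=0$.

(2) Let $F$ be $P$-tempered and $F'$ be $P$-anti-tempered. The sets $\{d_P\le b\}$ are open and exhaust $\cX_Q$, so
\[\Hom(F,F')=\lim_b\Hom\big(F_{\{d_P\le b\}},F'_{\{d_P\le b\}}\big).\]
By (1), the first argument on the right is $G$-tempered and the second is $G$-anti-tempered. So the limit is zero. Lemma \ref{formal} and \eqref{e:I} now give the decomposition. Stability under $\Sph_G$ follows from Lemma \ref{hecke}(1) and (S3).

(3) These functors commute with $r_P$, and their analogues for $M$ are $\Sph_M$-linear.

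(4) Apply (1) to the group $M_R$ and use $r_P=r_P^{M_R}r_R$. This gives $\cA(P\supset Q)\subset\cA(R\supset Q)$. Now take left orthogonals.
\end{proof}

We write $\temp_P$ for the projector onto $\cW(P\supset Q)$. It satisfies $r_P\temp_PF=\one^\temp\star r_PF$.

\begin{cor}\label{same}
If $F\in\cI(Q)$ restricts to zero on some $\{d_P>b\}$, then $F$ is $P$-tempered if and only if it is $G$-tempered.
\end{cor}

\begin{proof}
The object $\temp_PF$ also restricts to zero there. By Theorem \ref{blocks}(1), the decomposition triangle of $F$ for $P$ is therefore also its triangle for $G$.
\end{proof}

\subsection{Objects vanishing near infinity}\label{ss:ram}

\begin{prop}\label{ram}
An object of $\Shv(\cX)$ that is $*$-extended from a quasi-compact open substack is tempered.
\end{prop}

\begin{proof}
The stack $\cX$ has affine diagonal. So a quasi-compact open substack is stratified by quotients $Z/GL_n$ of algebraic spaces \cite[Proposition 3.5.9]{Kr}. Direct images from $Z$ generate $\Shv(Z/GL_n)$ under colimits: this is true for $Z=\mathrm{pt}$, and follows in general from the projection formula. Stratifying $Z$, we may assume that our object is $F=f_*F_0$, where $f:S\to\cX$ is a test scheme and $F_0$ is compact.

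Let $f':S'\to\cX$ be a connected smooth test scheme, and put
\[H=S'\times_\cX\Hecke\times_\cX S.\]
Over $S'\times S$, this classifies isomorphisms of the two bundles on $X\setminus x$ together with compatible isomorphisms of the two points of $\cZ$. So $H$ is ind-affine. It is also smooth of constant relative dimension over $\Hecke\times_\cX S$, which is a twisted form of $\Gr_G\times S$.

The object $f'^!(\cH\star F)$ is the direct image along $H\to S'$ of the pullback of $\cH\widetilde\boxtimes F_0$. Affine direct images are right t-exact. So if $\cH$ is bounded and in perverse degrees $\le-n$, this object lies in degrees $\le C-n$, with $C$ independent of $\cH$.

By (S2), $f'^!(\one^\atemp\star F)$ lies in degrees $\le-n$ for every $n$. On a scheme such an object is zero; in the $\ell$-adic case see \cite[\S1.1]{AGKRRV}. Hence $\one^\atemp\star F=0$.
\end{proof}

\begin{cor}\label{kernel}
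Let $\theta\in\fa$. If $F\in\cI(P)$ restricts to zero on $\{\mu_P\not\le\theta\}$, then $F$ is $G$-tempered.
\end{cor}

\begin{proof}
The object $r_PF$ is $*$-extended from the open substack of $\cX^M$ where the type is $\le\theta$. Over a component of $\Bun_M$ only finitely many such types occur, so this substack is quasi-compact there. By Proposition \ref{ram} for $M$, the object $F$ is $P$-tempered. On $\{\mu_P\le\theta\}$ we have $d_P\le\la\chi_P,\theta\ra$. Now apply Theorem \ref{blocks}(1).
\end{proof}

\section{The automorphic gluing theorem}\label{s:main}

In \S\ref{ss:state} we state the main theorem for level data, along with its anti-tempered version. In \S\ref{ss:deduce} we deduce the first from the second. In \S\ref{ss:K} we pass to arbitrary compact open subgroups.

\subsection{Statement of the main theorem}\label{ss:state}

For $R\in\Par$, let $\Tw_R$ be the poset of pairs $[P\supset Q]$ with $P\subset R$. The order is
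\[[P_1\supset Q_1]\le[P_2\supset Q_2]\iff Q_1\subset Q_2\subset P_2\subset P_1.\]
Thus $\Tw_G=\Tw(\Par)$. By Theorem \ref{blocks}, the functors $\Eis$ make $\cW(-\supset-)$ a diagram of $\Sph_G$-modules on $\Tw_R$. Their right adjoints $\temp_{P_1}\circ\CT$ are continuous. We obtain a linear adjunction
\[\gamma_R^L:\colim_{\Tw_R}\cW(P\supset Q)=\lim_{\Tw_R^\op}\cW(P\supset Q)\rightleftarrows\cI(R):\gamma_R .\]

\begin{thm}\label{main}
For every level datum and every $R$, the functor $\gamma_R$ is an equivalence.
\end{thm}

The following statement is proved in Section \ref{s:proof}.

\begin{thm}[Anti-tempered gluing]\label{atemp}
For every level datum, the constant terms define an equivalence
\[\cA(G\supset G)\xrightarrow{\ \simeq\ }\lim_{Q\ne G}\cA(G\supset Q).\]
\end{thm}

In particular, an object all of whose proper constant terms vanish is tempered.

\subsection{Deducing the main theorem from its anti-tempered version}\label{ss:deduce}

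\begin{proof}[Proof of Theorem \ref{main}]
We use induction on $R$. Put
\[\cC=\colim_{Q\subsetneq R}\cI(Q),\qquad\cC^\temp=\colim_{Q\subsetneq R}\cW(R\supset Q).\]
We view their objects as families $N=(N_Q)$ compatible with $\CT$. Let $\beta:\cI(R)\to\cC$ be given by the constant terms. Its left adjoint is $\beta^L(N)=\colim_Q\Eis(N_Q)$. By Theorem \ref{blocks}(3), $\temp_R$ acts termwise on $\cC$ and commutes with $\beta$ and $\beta^L$.

\emph{Step 1: the colimit is a pushout.} The poset $\Tw_R$ is the union of the downward closed subsets $J_1=\{P=R\}$ and $J_2=\{Q\ne R\}$. The colimit over $J_1$ is $\cW(R\supset R)$, and the colimit over $J_1\cap J_2$ is $\cC^\temp$.

We claim that the natural functor $\colim_{J_2}\cW\to\cC$ is an equivalence. The subset $J_3=\{P\ne R\}$ is cofinal in $J_2$. Indeed, its elements above $[P\supset Q]$ are the twisted arrows of the poset $\{Q':Q\subset Q'\subset P,\ Q'\ne R\}$, which has a least element and so is contractible.

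Next, $J_3$ is the union of the $\Tw_{R'}$ for $R'\subsetneq R$, and each chain lies in a least one of these. By \cite[\S4.2.3]{Lu} and the induction hypothesis,
\[\colim_{J_3}\cW=\colim_{R'\subsetneq R}\ \colim_{\Tw_{R'}}\cW=\colim_{R'\subsetneq R}\cI(R')=\cC.\]
This proves the claim. Passing to right adjoints, $\gamma_R$ becomes
\[\cI(R)\longrightarrow\cC\times_{\cC^\temp}\cW(R\supset R),\qquad F\mapsto(\beta F,\temp_RF).\]

\emph{Step 2: the anti-tempered part.} The functors $r_R$ are conservative. They carry the adjunction $(\beta^L,\beta)$ to the analogous adjunction for $M_R$. By Theorem \ref{atemp} for $M_R$, the counit $\beta^L\beta F\to F$ is invertible if $F$ is $R$-anti-tempered. Likewise the unit $N\to\beta\beta^LN$ is invertible if all $N_Q$ are $R$-anti-tempered.

\emph{Step 3: conclusion.} Let $(N,E)$ be an object of the fiber product, so that $\temp_RN\simeq\beta E$. Then $\gamma_R^L(N,E)$ is the pushout of $\beta^LN\leftarrow\beta^L\beta E\to E$. With $N'=\operatorname{cone}(\temp_RN\to N)$, we get a triangle
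\[E\to\gamma_R^L(N,E)\to\beta^LN'.\]
Its first term is $R$-tempered and its third term is $R$-anti-tempered.

It follows that the counit $\gamma_R^L\gamma_RF\to F$ is invertible on the tempered parts. It is invertible on the anti-tempered parts by Step 2. If $\gamma_R^L(N,E)=0$, then $E=0$ and $\beta^LN'=0$. Step 2 gives $N'=0$, hence $N=0$. So $\gamma_R$ is fully faithful and its left adjoint is conservative. Therefore it is an equivalence.
\end{proof}

\subsection{Arbitrary compact open subgroups}\label{ss:K}

Theorem \ref{main} contains Theorem \ref{A} for $K\subset G(\mathbf O)$. For general $K$, let $\cX^\bullet$ be the \v Cech nerve of the smooth cover $\Bun_{K_D}\to\Bun_K$. Choose $D'\ge D$ such that $K_{D'}$ acts trivially on $K/K_D$.

Each of the $n+1$ vertices gives a map $\cX^n\to\Bun_G$. This map presents $\cX^n$ as the stack attached to the level datum
\[\cZ=(K/K_D)^n\big/(K_D/K_{D'})\longrightarrow\BB G_{D'}.\]
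The $n+1$ bundles agree away from $\Sigma$. So the prestacks $\cX^n_Q$ and the Hecke action do not depend on the vertex.

\begin{lem}\label{indep}
The subcategories $\cI(Q)$, $\cN(Q)$, $\cW(P\supset Q)$ and $\cA(P\supset Q)$ of $\Shv(\cX^n_Q)$ do not depend on the vertex or on $D'$.
\end{lem}

\begin{proof}
The criterion of Proposition \ref{av}(1) only involves modifications away from $\Sigma$. This proves the claim for $\cI(Q)$, and hence for its orthogonal $\cN(Q)$.

Let $d$ and $d'$ be the functions $d_P$ of two presentations. The second bundle is a modification of the first along $\Sigma$, determined by the point of $\cZ$. The difference $d'-d$ depends only on the component of $\Gr_P$ containing this modification. So, for the first presentation, $d'-d$ is pulled back from $\cZ_P$.

Hence each set $Z=\{d=a,\ d'=a'\}$ is the preimage of a locally closed subset of $\cX^M_Q$ that is stable under Hecke modifications of degree zero at $x$. It follows that $F\mapsto F_Z$ preserves $\cI(Q)$ and commutes with $\temp_P$. So $F$ is $P$-tempered if and only if all $F_Z$ are. By Corollary \ref{same}, this holds if and only if all $F_Z$ are $G$-tempered.

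The last condition is symmetric in the two presentations. This proves the claim for $\cW(P\supset Q)$, and hence for its orthogonal $\cA(P\supset Q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Pullback along a map of level data commutes with $p^!$, $p_!$, $r_P$ and the Hecke actions of $G$ and $M$. So it preserves the four subcategories, and commutes with $\CT$ and $\temp_P$. For compatible choices of vertex, every face map of $\cX^\bullet$ comes from a map of level data.

By Lemma \ref{indep} and smooth descent, the decompositions of Proposition \ref{av} and Theorem \ref{blocks} descend to level $K$. Each block for $K$ is the limit of the blocks for the $\cX^n$. Thus $\gamma$ is a limit of the equivalences of Theorem \ref{main}.

A conservative functor that preserves both parts of a decomposition also detects them. So the blocks do not depend on $D$, and for $K\subset G(\mathbf O)$ they agree with the ones defined directly.
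\end{proof}

\section{Proof of the anti-tempered gluing theorem}\label{s:proof}

In \S\ref{ss:retract} we reduce Theorem \ref{atemp} to gluing near infinity. In \S\ref{ss:cancel} we stratify the boundary and prove a cancellation lemma. In \S\ref{ss:finish} we finish the proof.

\subsection{Reduction to gluing near infinity}\label{ss:retract}

Let $c$ be as in Lemma \ref{HN}(4). Fix $\theta\in\fa$ with $\la\alpha_i,\theta\ra\ge c$ for all $i$. Write $\partial$ for the closed subset $\{\mu_P\not\le\theta\}$ of $\cX_P$, and $\partial\cI(P)$ for the objects of $\cI(P)$ supported on it.

By Lemma \ref{HN}(1), $\Eis$ preserves these subcategories. Its right adjoint on them is $F\mapsto(\CT F)_\partial$. The following is Theorem \ref{B} for an arbitrary level datum.

\begin{thm}\label{infty}
The functor $\beta_\theta:\partial\cI(G)\to\lim_{P\ne G}\partial\cI(P)$ is an equivalence.
\end{thm}

\begin{proof}[Proof of Theorem \ref{atemp}]
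Consider the three diagrams $\cA(G\supset P)$, $\cI(P)$ and $\partial\cI(P)$ indexed by $P\in\Par^\op$, with constant terms as transition functors. The inclusion $\cA(G\supset P)\to\cI(P)$ and its left inverse $\one^\atemp\star-$ are maps of diagrams. So is
\[\cI(P)\to\partial\cI(P),\qquad F\mapsto F_\partial,\]
since it is right adjoint to an inclusion that commutes with $\Eis$.

This last functor is a localization, and its kernel consists of tempered objects by Corollary \ref{kernel}. Hence $\one^\atemp\star-$ factors through it as a map of diagrams. So the diagram $\cA(G\supset-)$ is a retract of $\partial\cI(-)$. The functor of Theorem \ref{atemp} is therefore a retract of $\beta_\theta$, and a retract of an equivalence is an equivalence.
\end{proof}

\subsection{The cancellation lemma}\label{ss:cancel}

If $G$ is a torus, both sides of Theorem \ref{infty} are zero. So assume $I\ne\emptyset$, and order $I$ totally. Let $\check\rho\in\fa$ satisfy $\la\alpha_i,\check\rho\ra=1$ for all $i$. For $\mu\in\Lambda$, put
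\[h(\mu)=\max_i\frac{\la\varpi_i,\mu-\theta\ra}{\la\varpi_i,\check\rho\ra},\]
and let $j(\mu)$ be the largest index attaining the maximum. Then $\mu\not\le\theta$ if and only if $h(\mu)>0$. Writing $h=h(\mu)$ and $j=j(\mu)$, we have
\[\mu=\theta+h\check\rho-\sum_{i\ne j}a_i\check\alpha_i\qquad\text{with }a_i\ge0.\]
Since $\la\alpha_j,\check\alpha_i\ra\le0$ for $i\ne j$, we obtain
\begin{equation}\label{e:large}
\la\alpha_{j(\mu)},\mu\ra>c\qquad\text{whenever }\mu\not\le\theta.
\end{equation}

The map $\mu\mapsto(h(\mu),j(\mu))$ is monotone for the lexicographic order, and $h$ has discrete image. List the pairs with $h>0$ in increasing order as $(h_n,j_n)$, for $n\ge1$. Let $n(\mu)$ be the number of the pair attached to $\mu$, with $n(\mu)=0$ if $\mu\le\theta$.

This gives strata $\cX_P\la n\ra=\{n(\mu_P)=n\}$, and the unions $\cX_P\la\ge n\ra$ are closed. We write $F_{\la n\ra}$ and $F_{\la\ge n\ra}$ for the corresponding truncations of $F$.

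By Lemma \ref{HN}(1), $\Eis$ preserves the property of being supported on $\cX_P\la\ge n\ra$. So a morphism $\Eis F'\to F$ functorially induces morphisms $\Eis(F'_{\la\ge n\ra})\to F_{\la\ge n\ra}$. Taking cones gives morphisms $\Eis(F'_{\la n\ra})\to F_{\la n\ra}$.

\begin{lem}[Cancellation]\label{cancel}
Let $n\ge1$ and $j_n\in I_P$, and define $P'$ by $I_{P'}=I_P\setminus\{j_n\}$. Let $F\in\cI(P)$ and $F'\in\cI(P')$.
\begin{enumerate}
\item The map $p$ restricts to a map $p_n:\cX_{P'}\la n\ra\to\cX_P\la n\ra$ that preserves types, and $p_n^!$ is an equivalence.
\item The restriction of $\CT F$ to $\cX_{P'}\la n\ra$ is $p_n^!(F|_{\cX_P\la n\ra})$.
\item The object $\Eis(F'_{\la n\ra})$ restricts to zero on $\cX_P\la m\ra$ for $m\ne n$.
\item A morphism $\Eis F'\to F$ induces an isomorphism $\Eis(F'_{\la n\ra})\to F_{\la n\ra}$ if and only if its adjoint $F'\to\CT F$ is an isomorphism on $\cX_{P'}\la n\ra$.
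\end{enumerate}
\end{lem}

\begin{proof}
(1) By \eqref{e:large} and Lemma \ref{HN}(3), $p_n$ is defined, preserves types and is bijective on geometric points. By Lemma \ref{HN}(1), its source is closed in $p^{-1}(\cX_P\la n\ra)$. So $p_n$ is pseudo-proper.

Its diagonal is a closed embedding that is surjective on points. Base change therefore gives $p_n^!p_{n!}\simeq\mathrm{Id}$. By surjectivity, every integral test scheme of the target has a dense open subset that lifts after a finite surjective base change. Noetherian induction shows that $p_n^!$ is conservative. Hence it is an equivalence.

(2) Let $M=M_P$. The restriction of $p^!F$ to $\cY_{P'}=\cY_P\times_{\cX^M}\cY^M_{P'}$ is pulled back from $\cY^M_{P'}$. By \eqref{e:large} and Lemma \ref{HN}(4), on the $n$-th stratum it is then pulled back from $\cX^{M_{P'}}$. So $(p^!F)_{\la n\ra}$ already lies in $\cI(P')$. The claim follows because $\Av$ commutes with truncation.

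(3) This is base change, since $p^{-1}(\cX_P\la m\ra)$ is disjoint from $\cX_{P'}\la n\ra$.

(4) By (3), it suffices to restrict to $\cX_P\la n\ra$. There the morphism is
\[p_{n!}(F'|_{\cX_{P'}\la n\ra})\to F|_{\cX_P\la n\ra}.\]
By (2), its adjoint is the restriction of $F'\to\CT F$. Now use (1).
\end{proof}

\subsection{Finishing the proof}\label{ss:finish}

Let $P_n$ be the maximal parabolic with $I_{P_n}=I\setminus\{j_n\}$. The left adjoint of $\beta_\theta$ is $\beta_\theta^L(N)=\colim_{P\ne G}\Eis(N_P)$. We first deduce Theorem \ref{infty} from two lemmas, in which $N$ is an object of $\lim_{P\ne G}\partial\cI(P)$.

\begin{lem}\label{unit}
For each $n\ge1$, the $P_n$-component of the unit $N\to\beta_\theta\beta_\theta^LN$ is an isomorphism on $\cX_{P_n}\la n\ra$.
\end{lem}

\begin{lem}\label{vanish}
If $N_{P_n}$ restricts to zero on $\cX_{P_n}\la n\ra$ for every $n\ge1$, then $N=0$.
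\end{lem}

\begin{proof}[Proof of Theorem \ref{infty}]
By Lemma \ref{unit}, the cone of the unit satisfies the hypothesis of Lemma \ref{vanish}. So $\beta_\theta^L$ is fully faithful. By Lemma \ref{cancel}(1),(2) with $P=G$, the $P_n$-component of $\beta_\theta F$ determines the restriction of $F$ to the $n$-th stratum. So $\beta_\theta$ is conservative, and hence an equivalence.
\end{proof}

\begin{proof}[Proof of Lemma \ref{unit}]
Put $F=\beta_\theta^LN$ and
\[F^m=\colim_{P\ne G}\Eis\big((N_P)_{\la\ge m\ra}\big).\]
Then $F^1=F$, and $F^m$ is supported on $\cX\la\ge m\ra$. The cone of $F^{m+1}\to F^m$ is the colimit of the diagram $P\mapsto\Eis((N_P)_{\la m\ra})$.

By Lemma \ref{cancel}(4), this diagram inverts each arrow $P'\subset P$ that adds the vertex $j_m$. So it is the left Kan extension of its restriction to $\{P:j_m\notin I_P\}$. That poset has the final object $P_m$. Hence
\[\operatorname{cone}(F^{m+1}\to F^m)\simeq\Eis\big((N_{P_m})_{\la m\ra}\big).\]
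By Lemma \ref{cancel}(3), this cone restricts to zero on all strata except the $m$-th.

It follows that $F^n\to F$ is an isomorphism on $\cX\la\ge n\ra$, so that $F^n=F_{\la\ge n\ra}$ for all $n$. Therefore the canonical map $\Eis((N_{P_n})_{\la n\ra})\to F_{\la n\ra}$ is an isomorphism. Lemma \ref{cancel}(4) with $P=G$ gives the claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{vanish}]
Fix $\varrho>0$. The set $\{\mu\in\Lambda:\|\mu\|\le\varrho\}$ is a finite poset. We show by descending induction on $\mu$ in this set that $N_P|_{\cX_P(\mu)}=0$ for all $P\ne G$. Since $\varrho$ is arbitrary, this proves the lemma.

The claim is clear if $\mu\le\theta$. Otherwise let $n=n(\mu)$. If $j_n\in I_P$, Lemma \ref{cancel}(1),(2) lets us replace $P$ by $P'$. So we may assume $P\subset P_n$.

The restriction of $N_P$ to $\cX_P(\mu)$ then equals that of $\Av\,p^!N_{P_n}$. As $\Av$ commutes with truncation, it suffices to show that $N_{P_n}$ restricts to zero on every locus $\cX_{P_n}(\mu')$ that meets $p(\cX_P(\mu))$.

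By Lemma \ref{HN}(1), such a $\mu'$ satisfies $\mu'\ge\mu$ and $\|\mu'\|\le\varrho$. If $\mu'=\mu$, the vanishing is the hypothesis of the lemma. If $\mu'>\mu$, it is the induction hypothesis.
\end{proof}

This completes the proofs of Theorems \ref{A} and \ref{B}.

\begin{rem}\label{sharp}
Take $G=PGL_2$ and $K=K_D$, and suppose that $e=2g-2+\deg D$ is positive. Identify types with integers by pairing with the simple root. Theorem \ref{B} fails if $0\le\theta<e$.

Indeed, the line bundle $\cL=\omega_X(D)$ has degree $e$ and $H^1(X,\cL(-D))\ne0$. So there is a nonzero sheaf $E$ on the degree $e$ part of $\cY_B$ with $q_\flat E=0$. In positive degrees, $p$ induces equivalences on the sheaves on strata, as in Lemma \ref{cancel}(1). Hence $p_!\iota_*E$ is a nonzero object of $\partial\cI(G)$ killed by $\beta_\theta$.
\end{rem}

\end{document}
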